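\documentclass{amsart}
\usepackage{amssymb}

\newcommand\RR{\mathbb{R}}
\newcommand\PP{\mathbb{P}}
\newcommand\HH{\mathbb{H}}
\newcommand\SL{\operatorname{SL}}
\newcommand\SO{\operatorname{SO}}
\newcommand\im{\operatorname{Im}}
\newcommand\re{\operatorname{Re}}
\newcommand\supp{\operatorname{supp}}
\newcommand\dist{\operatorname{dist}}
\newcommand\Id{\operatorname{Id}}
\newcommand\fraka{{\mathfrak a}}
\newcommand\calA{{\mathcal A}}
\newcommand\calB{{\mathcal B}}
\newcommand\calN{{\mathcal N}}
\newcommand\calP{{\mathcal P}}
\newcommand\calW{{\mathcal W}}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[lemma]{Definition}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}

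\title[The resolvent on asymptotically symmetric spaces]
{Analytic continuation of the resolvent of the Laplacian on
asymptotically symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the resolvent of the Laplacian continues meromorphically
across the continuous spectrum on any complete manifold which near
infinity is locally exponentially close to a symmetric space of
noncompact type, of any rank. No global comparison with the model is
assumed, so the structure at infinity may be curved. For the model
$\SL(3)/\SO(3)$ it may be a non-Desarguesian smooth projective plane.
Complex scaling is replaced by a repeated decomposition into outgoing
wave packets.
\end{abstract}

\maketitle

\section{Introduction}
Geometric scattering theory asks how much of the analysis on a model
space survives when the model is imitated only near infinity. In rank
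one the basic answer is the theorem of Mazzeo and Melrose \cite{MM}: the
resolvent of an asymptotically hyperbolic metric continues
meromorphically across the spectrum, whatever the conformal structure of
the boundary. (See \cite{Gu,Va} for the precise region and \cite{EMM}
for the complex hyperbolic case.) Mazzeo and Vasy \cite{MV2} obtained
the continuation on $\SL(3)/\SO(3)$, as a step toward symmetric spaces of
higher rank and their geometric perturbations. All symmetric spaces of
noncompact type were then treated in \cite{MV3} and by Strohmaier
\cite{St}. Further sheets for $\SL(3)/\SO(3)$ are described in
\cite{HPP}, and Riemannian products in \cite{MV1}.

These higher rank arguments use an exact global symmetry or product
structure. The resolvent identity carries them over to metrics which
differ from the model by an exponentially decaying tensor. A change of
the structure at infinity, however, is not a decaying perturbation, or
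even a bounded one. The study of such changes in higher rank was
proposed by Biquard and Mazzeo \cite{BM1,BM2}, and we know of no
continuation theorem which allows them when the model is irreducible.
We prove one here.

Let $X=G/K$ be a symmetric space of noncompact type with metric $g_X$
and base point $o$. Let $\fraka$ be a Cartan subspace, identified with
its dual, $\fraka^+$ the closed positive chamber, $W$ the Weyl group and
$\rho$ the half-sum of the positive roots with multiplicities. The
Cartan projection $H_X:X\to\fraka^+$ is defined by
$x\in K\exp(H_X(x))o$. The spectrum of $\Delta_X$ is
$[\lambda_0,+\infty)$, where $\lambda_0=|\rho|^2$.

\begin{Def}\label{def:as}
Let $0<\delta\le\frac12$. A complete Riemannian manifold $(M,g)$ with
$\dim M=\dim X$ is {\em asymptotically symmetric}, with model $X$ and
order $\delta$, if there are a constant $C$ and a continuous proper map
$H_M:M\to\fraka^+$ with the following property. Put $r=|H_M|$. Whenever
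$r(x)\ge C$, there are $y\in X$ and an embedding
$\iota:B(y,\delta r(x))\to M$ with $\iota(y)=x$ and
\[
\|\iota^*g-g_X\|_{C^2}\le Ce^{-\delta r(x)},\qquad
|H_M\circ\iota-H_X|\le C.
\]
\end{Def}

The functions $e^{-\alpha(H_M)}$, with $\alpha$ a simple root, play the
role of boundary defining functions. The embeddings are not required to
fit together, and nothing is assumed about compact parts of $M$.

\begin{thm}\label{thm:main}
Let $M$ be asymptotically symmetric with model $X$ and order $\delta$.
There is $c=c(X,\delta)>0$ such that
\[
R(\sigma)=(\Delta_g-\lambda_0-\sigma^2)^{-1}:
L^2_c(M)\longrightarrow H^2_{\mathrm{loc}}(M)
\]
continues meromorphically from $\{\im\sigma>0,\ \re\sigma\ne0\}$ to
\[
\{\im\sigma>-c\min(1,|\re\sigma|),\ \re\sigma\ne0\},
\]
with poles of finite rank.
\end{thm}

By Stone's formula, it follows that $\Delta_g$ has no singular
continuous spectrum in $(\lambda_0,+\infty)$, and that its eigenvalues
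there have finite multiplicity and form a discrete subset of this
interval. The region in the theorem is smaller than the one obtained in
\cite{MV2,MV3,St} for $X$ itself. We return to this in \S5.

For $X=\SL(3)/\SO(3)$ the structure at infinity is the manifold of
incident point--line pairs in the real projective plane, with its two
circle fibrations. More generally, let a closed three-manifold $Y$ fibre
in circles over two closed surfaces, $\pi:Y\to\Sigma$ and
$\pi':Y\to\Sigma'$, and put $\ell_1=\ker d\pi'$, $\ell_2=\ker d\pi$. We
call $Y$ a {\em double fibration} if the lines $d\pi(\ell_1)$ and
$d\pi'(\ell_2)$ define diffeomorphisms of $Y$ onto $\PP(T\Sigma)$ and
$\PP(T\Sigma')$. Write $s_1,s_2$ for the simple roots, as coordinates on
$\fraka$.

\begin{thm}\label{thm:planes}
For every double fibration $Y$ there is an asymptotically symmetric
manifold with model $\SL(3)/\SO(3)$, each end of which is
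$Y\times\fraka^+$ with one family of circles collapsed over each wall.
Along interior directions of $\fraka^+$ its metric is asymptotic to
\begin{equation}\label{eq:gY}
g_Y=|ds|^2+e^{2s_1}\theta_1^2+e^{2s_2}\theta_2^2
+e^{2(s_1+s_2)}\theta_3^2.
\end{equation}
Here $(\theta_1,\theta_2,\theta_3)$ is a coframe on $Y$, defined up to
signs, with $\ell_1=\ker\theta_2\cap\ker\theta_3$ and
$\ell_2=\ker\theta_1\cap\ker\theta_3$.
\end{thm}

Any hypersurface in $\RR\PP^2\times(\RR\PP^2)^*$ which is
$C^\infty$-close to the incidence manifold is a double fibration. If we
push the incidence manifold off exactly one of the thirty flags of a
general Desargues configuration, then Desargues' theorem fails, so $Y$
is not isomorphic to the classical example. A diffeomorphism of $Y$ can
make two metrics \eqref{eq:gY} uniformly equivalent only if it matches
their line fields. These examples are therefore the rank two
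counterparts of asymptotically hyperbolic metrics with curved conformal
infinity. Theorem~\ref{thm:main} applies to them, and to all their
perturbations which decay exponentially in $C^2$.

Complex scaling is not available on such spaces. As explained in
\cite{MV2}, the scaled Laplacian is not elliptic, only its radial part
is, and here there is no radial part. Instead we follow an outgoing wave
through an infinite sequence of local models. The guiding ideas come
from Euclidean scattering: the phase space decompositions of Enss
\cite{En}, the asymptotic velocity of Derezi\'nski \cite{De}, and Graf's
device \cite{Gr} of ignoring small components near a collision plane.
Convergence is enforced by an escape function, as in the work of Helffer
and Sj\"ostrand \cite{HS} and of Faure and Sj\"ostrand \cite{FS}.

The mechanism can be seen on $\HH^2$. Superpose Poisson transforms of a
bump function on the boundary circle, with frequencies near $k$. The
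result is a wave packet located near $o$ which travels only toward the
support of the bump. Let it travel a distance $T$, and cut the bump into
pieces of length $e^{-T}$. After an isometry, each piece gives a packet
of the original kind. The new packets are small enough to be moved into
new charts, and each remembers its direction. The errors are
exponentially small in $T$, and we take $T$ proportional to $r$. In
higher rank the pieces are anisotropic, and near a wall part of the
direction has to be forgotten.

In \S2 we collect the facts about $M$ that we need and prove
Theorem~\ref{thm:planes}. Packets are defined in \S3, where we prove
Theorem~\ref{thm:main} granting a proposition about a single step. That
proposition concerns only $X$ and is proved in \S4. Some open questions
are listed in \S5.

\section{The structure of $M$}
Our estimates are pointwise, in terms of Harish-Chandra's spherical
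function $\Xi$. We regard it as an isometry-invariant function
$\Xi(x,y)$ of two points, and put $\Xi(x)=\Xi(o,x)$. Recall from
\cite{GV} that
\begin{equation}\label{eq:Xi}
1\le e^{\rho(H_X(x))}\Xi(x)\le C(1+d(o,x))^N,\qquad
\int_K\Xi(\kappa x,y)\,d\kappa=\Xi(x)\Xi(y).
\end{equation}
Hence $\int_{B(o,R)}\Xi^2$ grows polynomially in $R$, and for any
function $\vartheta\ge0$,
\begin{equation}\label{eq:conv}
\int_X\vartheta(d(y,y'))\,\Xi(y,y')\,\Xi(y',x)\,dy'
=\Xi(y,x)\int_X\vartheta(d(o,y'))\,\Xi(y')^2\,dy'.
\end{equation}

A {\em chart at} $x\in M$ is an embedding as in
Definition~\ref{def:as}, precomposed with any isometry of $X$. It comes
with a point $o'\in X$ such that $r\circ\iota=d(o',\cdot)+O(1)$, and
such that $e^{-\rho(H_M)}\circ\iota$ is comparable to $\Xi(o',\cdot)$ up
to a power of $r$. After halving $\delta$, restrictions of countably
many embeddings serve for all $x$, so all choices of charts below can be
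made measurably.

\begin{lemma}\label{lem:chart}
There is $\delta_1=\delta_1(X,\delta)\in(0,\delta/8)$ with the following
property. Let $\iota$ be a chart at $x=\iota(y)$, with $r=r(x)$ large,
and let $y'\in B(y,\delta_1r)$. Any chart $\iota'$ at $\iota(y')$ can be
precomposed with an isometry so that $(\iota')^{-1}\iota$ fixes $y'$ and
moves the points of $B(y',2\delta_1r)$ by at most $e^{-\delta r/4}$.
\end{lemma}

\begin{proof}
The map $t=(\iota')^{-1}\iota$ is defined on this ball. It preserves the
metric, the connection and the curvature tensor up to errors
$O(e^{-\delta r/2})$. The orbit of the curvature tensor under the
orthogonal group is a compact submanifold, so $dt_{y'}$ is within
$O(e^{-\delta r/2})$ of a linear isometry preserving curvature. Such a
linear map extends to an isometry of $X$. We may thus assume that
$t(y')=y'$ and $dt_{y'}=\Id+O(e^{-\delta r/2})$. Geodesics from $y'$ are
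sent to curves with acceleration $O(e^{-\delta r/2})$. By Gronwall's
inequality their points are displaced by
$O(e^{-\delta r/2+C\delta_1r})$, with $C=C(X)$.
\end{proof}

For $r(x)$ large and $\iota$ a chart at $x=\iota(y)$, put
$\Xi_M(x',x)=\Xi(\iota^{-1}x',y)$ if $d(x,x')\le\delta_1r(x)/2$, and
$\Xi_M(x',x)=0$ otherwise. By the lemma, using any other chart at $x$ or
at $x'$ changes this by a bounded factor. The next lemma is a local form
of Herz's bound \cite{Hz} for positive convolution operators.

\begin{lemma}\label{lem:schur}
For each $c'>0$, the operator $\calN_{c'}$ with kernel
$\Xi_M(x',x)e^{-c'r(x)}1_{r(x)\ge R_0}$ has norm on $L^2(M)$ tending to
$0$ as $R_0\to\infty$.
\end{lemma}

\begin{proof}
Apply Schur's test with the function $e^{-\rho(H_M)}$. Compute the
integral in $x'$ in a chart at $x$, and the integral in $x$ in a chart
at $x'$. By \eqref{eq:conv}, each reproduces the test function up to a
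factor $O(r^Ne^{-c'r/2})$.
\end{proof}

The rest of this section is not used in the proof of
Theorem~\ref{thm:main}.

\begin{proof}[Proof of Theorem~\ref{thm:planes}]
In horospherical coordinates, a multiple of the Killing metric on
$X=\SL(3)/\SO(3)$ is
\begin{equation}\label{eq:model}
g_X=|ds|^2+e^{2s_1}du^2+e^{2s_2}dp^2+e^{2(s_1+s_2)}(dv-p\,du)^2,
\end{equation}
where $|ds|^2=\frac43(ds_1^2+ds_1ds_2+ds_2^2)$. If $s\in\fraka^+$ and
$(u,v,p)$ is bounded, then $H_X=s+O(1)$. Associate to a point of $X$ the
inner product $q=e^{2s_1}du^2+e^{2(s_1+s_2)}(dv-p\,du)^2$ on the tangent
plane at $(u,v)\in\RR^2$. This identifies $X$ with the bundle of inner
products over $\RR^2$. The metric becomes $\|dq\|^2+q$, where
\[
\|dq\|^2=ds_2^2+e^{2s_2}dp^2+\tfrac13(2ds_1+ds_2)^2
\]
is a $\mathrm{GL}(2)$-invariant metric on the fibre.

Fix a metric $q_0$ on $\Sigma$, with Levi-Civita connection $\nabla$,
and give the bundle of inner products on $T\Sigma$ the metric
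$g_\Sigma=\|\nabla q\|^2+q$. Let $e^{2s_1}\le e^{2(s_1+s_2)}$ be the
eigenvalues of $q$ relative to $q_0$. Where $s_2>0$, the first
eigendirection is a point of $\PP(T\Sigma)=Y$, and
\[
g_\Sigma=|ds|^2+e^{2s_1}\theta_1^2+4\sinh^2(s_2)\,\hat\theta^2
+e^{2(s_1+s_2)}\theta_3^2.
\]
Here $\theta_1,\theta_3$ are the tautological forms and $\hat\theta$ is
the connection form of $q_0$. Subtract a multiple of $\theta_1$ from
$\hat\theta$ to get a form $\theta_2$ vanishing on $\ell_1$. Then
$d\theta_3=\pm\theta_1\wedge\theta_2$. With $g_Y$ as in \eqref{eq:gY},
and norms taken with respect to $g_Y$,
\[
g_\Sigma-g_Y=O(e^{s_2-s_1}+e^{-2s_2}),\qquad s_1\ge s_2\ge1.
\]

Do the same on $\Sigma'$ with the indices $1,2$ exchanged, obtaining
forms $\theta_i'$ and coordinates $s_i'$. Identify the two copies of
$Y\times\fraka$ by requiring $e^{s_i'}|\theta_i'|=e^{s_i}|\theta_i|$ on
$\ell_i$ for $i=1,2$. Then $s'-s$ is a smooth function on $Y$, and
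$e^{s_i'}\theta_i'=\pm e^{s_i}\theta_i$ modulo $\theta_3$. The formula
for $d\theta_3$ gives
$e^{s_1'+s_2'}\theta_3'=\pm e^{s_1+s_2}\theta_3$. Therefore
\[
g_{\Sigma'}-g_Y=O(e^{s_1-s_2}+e^{-s_1}),\qquad s_2\ge s_1\gg1.
\]

Patch $g_\Sigma$, $g_Y$ and $g_{\Sigma'}$ with a homogeneous partition
of unity subordinate to the cones $\{s_1>2s_2\}$,
$\{s_1/3<s_2<3s_1\}$ and $\{s_2>2s_1\}$. For large $|s|$ this gives an
end with compact cross-section. Fill it in, or take its double, to get
$M$. Let $H_M$ interpolate between $s$ and $s'$. The metrics being
patched differ by exponentially small tensors on the overlaps, so it is
enough to find charts for each of them separately.

Suppose first that $s_1\ge\frac32s_2$ at $x$. Normal coordinates $(u,v)$
for $q_0$ identify the two bundles of inner products near the fibre
containing $x$. On the model ball of radius $\delta r$ we have
$|u|+|v|\le e^{-s_1+C\delta r}$, so for small $\delta$ this
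identification embeds the ball, and $H_X=s+O(1)$ on it. A unit vector
projects to a vector of $q_0$-length at most $e^{-s_1}$, and a
$q_0$-bounded endomorphism has $q$-norm $O(e^{s_2})$. Hence
$\nabla q-dq=O(e^{s_2-s_1})$, which is exponentially small. The case
$s_2\ge\frac32s_1$ is symmetric.

Suppose next that $\frac14\le s_1/s_2\le4$. Choose coordinates $(u,v)$
on $\Sigma$ in which the leaf of $\ell_1$ through the given point of $Y$
projects to $\{v=0\}$, and let $p$ be the slope. In the coordinates
$(u,v,p)$, centred at that point, $\ell_2$ is spanned by $\partial_p$
and $\ell_1$ by $\partial_u+p\,\partial_v+f\partial_p$, with
$f(u,0,0)=0$. Rescale $u$ and $v$ so that, up to signs,
\[
\theta_3=e_3(dv-p\,du),\qquad \theta_1\equiv e_1\,du,\qquad
\theta_2\equiv e_2(dp-f\,du)\pmod{\theta_3},
\]
with $e_i(0)=1$. By compactness this can be done with uniform bounds. On
the model ball, $u$, $p$ and $v$ are at most $e^{C\delta r}$ times
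$e^{-s_1}$, $e^{-s_2}$ and $e^{-s_1-s_2}$ respectively, and
$f=O(|p|+|v|)$. So the ball is embedded, and $g_Y$ differs from
\eqref{eq:model} by $O(e^{-\min(s_1,s_2)+C\delta r})$.

All these bounds persist under differentiation along the orthonormal
frames in which the metrics are written. This verifies
Definition~\ref{def:as} for small $\delta$.
\end{proof}

\section{Outgoing packets}
We use the Fourier transform on $X$ in the notation of
\cite[Chapter III]{He}. Let $B$ be the Furstenberg boundary, with base
point $b_0$ and open cell $\bar Nb_0$. Let $A(x,b)\in\fraka$ be the
horospherical coordinate, so that $A(\kappa e^Ho,\kappa b_0)=H$ for
$\kappa\in K$. For $\gamma\in G$,
\begin{equation}\label{eq:cocycle}
A(\gamma x,\gamma b)=A(x,b)+A(\gamma o,\gamma b),\qquad
d(\gamma b)=e^{-2\rho(A(\gamma o,\gamma b))}db.
\end{equation}
Put $e_{\lambda,b}(x)=e^{\la i\lambda+\rho,A(x,b)\ra}$ and
$\lambda^2=\la\lambda,\lambda\ra$, the pairing being bilinear. Then
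$(\Delta_X-\lambda_0)e_{\lambda,b}=\lambda^2e_{\lambda,b}$. The Fourier
transform of $u$ is $\tilde u(\lambda,b)=\int_Xu\,e_{-\lambda,b}$. We
normalize the Plancherel measure
$d\varpi=|\mathbf c(\lambda)|^{-2}d\lambda$ on $\fraka$ so that
$u=\int_{\fraka^+\times B}\tilde u\,e_{\lambda,b}\,d\varpi\,db$.

For a function $m(\lambda,b)$ decreasing rapidly in $\lambda$, set
\[
[m]_y(x)=\int_{\fraka\times B}m(\lambda,b)\,e_{\lambda,b}(x)\,
e_{-\lambda,b}(y)\,d\varpi\,db.
\]
One should think of $[m]_y$ as a source at $y$ which emits only in the
directions selected by $m$. By \eqref{eq:cocycle},
$[m]_{\gamma y}(\gamma x)=[m(\cdot,\gamma\,\cdot)]_y(x)$. Write
$\|m\|_N=\sup(1+|\lambda|)^N|m|$, the supremum being over real
$\lambda$. Since $\int_Be_{0,b}(x)e_{0,b}(y)\,db=\Xi(x,y)$, for
$N=N(X)$ large we have
\begin{equation}\label{eq:trivial}
|\nabla^j[m]_y|\le C\|m\|_N\,\Xi(y,\cdot),\qquad j\le2.
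\end{equation}

Fix $k>0$ and put $k_1=\min(1,k)$. We shall continue the resolvent to a
disc $|\sigma-k|<\varrho$, and we write $z=\sigma^2$. Three small
parameters $\epsilon\gg\tau\gg\eta$ will be chosen in this order,
depending only on $X$ and $\delta$, and always $\varrho\le\eta k_1$.
Given a large parameter $T$, the notation $f\lesssim f'$ means
$|f|\le CT^Ne^{C_*\varrho T}f'$. Here $C$ and $N$ may depend on $k$ and
the parameters, but $C_*$ depends only on $X$. A quantity is
{\em negligible} if it is $\lesssim e^{-ck_1T}$, where $c>0$ is
independent of $k$ and $\varrho$.

For $U\subset\fraka$ let $\chi^T_U$ be the convolution of $1_U$ with the
multiple of $e^{-T\lambda^2/k}$ of integral one. It is entire, additive
in $U$, and satisfies
\begin{equation}\label{eq:window}
|\chi_U^T(\lambda)|\le C\exp\Big(\frac Tk|\im\lambda|^2
-\frac T{2k}\dist(\re\lambda,U)^2\Big).
\end{equation}
The multiplier which moves a wave of frequency $k$ a distance $T$ is
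\[
f_T(\lambda)=\exp\Big(-\frac{iT}{2k}(\lambda^2-z)
-\frac T{k^3}(\lambda^2-z)^2\Big).
\]
It equals $1$ where $\lambda^2=z$.

Choose an even function $h_0$ with $\hat h_0\in C_c^\infty(-1,1)$, such
that $h_0(\sqrt{\lambda_0+z})\ne0$ on the closed disc. Put
$h(\Delta)=h_0(\sqrt\Delta)/h_0(\sqrt{\lambda_0+z})$, and write
$h(\lambda)$ for the corresponding multiplier on $X$. On $X$ or on $M$,
\begin{equation}\label{eq:h}
\Id=(\Delta-\lambda_0-z)\,h_1(\Delta)+h(\Delta).
\end{equation}
Here $h_1(\Delta)$ maps $L^2$ to the domain of $\Delta$, and $h(\Delta)$
is smoothing. By finite propagation speed, both enlarge supports by at
most $1$.

For a set $I$ of simple roots let $B\to B_I=G/P_I$ be the projection to
the partial flag manifold, where $B_\emptyset=B$. Fix a nonzero
$a_0\in C_c^\infty(\bar Nb_0)$ with $a_0\ge0$. For each $I$ fix
$a_I\in C^\infty(B_I;[0,1])$, compactly supported in the image of
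$\bar Nb_0$ and equal to $1$ on the image of $\supp a_0$. We regard
$a_I$ as a function on $B$. For a unit vector $\nu\in\fraka^+$ put
\[
I(\nu)=\{\alpha\text{ simple}:\alpha(\nu)\le\tau\},\qquad
V(\nu)=\fraka^+\cap B(k\nu,5\eta k).
\]
The constant $C_1=C_1(X)$ in the next definition is fixed in \S4.

\begin{Def}
A {\em packet} with base point $y\in X$ and scale $T_-$ is a function
$\Phi=[m]_y$, together with the data defining it, of one of two kinds.
\begin{enumerate}
\item An {\em initial} packet has $m=h\chi^{T_-}_{\fraka^+}$.
\item A {\em directed} packet has
$m=\chi^{T_-}_{V(\nu)}(\lambda)\,a_{I(\nu)}(\gamma^{-1}b)$, where
$\nu\in\fraka^+$ is a unit vector, $\gamma\in G$ and
$d(\gamma o,y)\le C_1\eta T_-$. Its {\em predecessor} is the point
$y_-=\gamma e^{-T_-\nu}o$.
\end{enumerate}
\end{Def}

The $W$-translates of $\chi^{T_-}_{\fraka^+}$ sum to $1$, so an initial
packet is just $h(\Delta_X)\delta_y$. A directed packet emits away from
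its predecessor. The following is proved in \S4.

\begin{prop}\label{prop:step}
There is $L=L(X)\ge8$ such that the following holds when $\tau$ and
$\eta/\tau$ are small. Let $\Phi=[m]_y$ be a packet, let $T$ be large
with $T/2\le T_-\le2T$, and put $\Psi=[m(1-f_T)/(\lambda^2-z)]_y$, so that
\[
(\Delta_X-\lambda_0-z)\Psi=\Phi-[f_Tm]_y.
\]
\begin{enumerate}
\item $\Phi$, $\Psi$ and their first two derivatives are
$\lesssim\Xi(y,\cdot)$. Outside $B(y,LT/4)$ they are bounded by a
negligible multiple of $\Xi(y,\cdot)$.
\item Up to an error bounded by a negligible multiple of $\Xi(y,\cdot)$,
\[
[f_Tm]_y=\int\Phi'\,d\mu(\Phi').
\]
Here $\mu$ is a complex measure, holomorphic in $z$, on directed packets
with scale $T$ and predecessor $y$. The image of $|\mu|$ under the base
point map has density $\lesssim\Xi(y,\cdot)$.
\item If $\Phi$ is directed, then for $\mu$-almost every $\Phi'$, with
base point $y'$, there is a unit speed geodesic $\xi$ such that
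$y_-,y,y'$ are within $C(X)\tau T$ of $\xi(-T_-),\xi(0),\xi(T)$.
\item If $\im\sigma>\varrho/2$ and $\varrho/k_1$ is small, then
$|\Psi|\le C\,\Xi(y,\cdot)$, and the density in {\rm(ii)} is at most
$CT^Ne^{-\varrho T/4}\,\Xi(y,\cdot)$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $D=\Delta_g-\lambda_0-z$. We construct a right parametrix for $D$
in four stages. Put $\epsilon=\delta_1/(8L)$. The radius $R_0$ is chosen
last, and is large.

\medskip
{\em One step on $M$.} A {\em state} at $x\in M$ consists of a chart
$\iota$ at $x=\iota(y)$ and a packet $\Phi$ with base point $y$. To it we
attach the step length $T=\epsilon r(x)$. We call the state
{\em active} if $r(x)\ge R_0$. Let $\zeta$ be a cutoff with bounded
derivatives, equal to $1$ on $B(y,LT)$ and supported in $B(y,LT+1)$. Put
\[
\Phi^M=\iota_*(\zeta\Phi),\qquad\Psi^M=\iota_*(\zeta\Psi).
\]

Take an active state. Each packet $\Phi'$ in
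Proposition~\ref{prop:step}(ii) has its base point $y'$ within
$(1+C_1\eta)T$ of $y$. Give it the chart $\iota'$ at $x'=\iota(y')$
provided by Lemma~\ref{lem:chart}. We call the resulting states the
{\em children} of the given one. Their step lengths are
$T'=T(1+O(\epsilon))$, so the proposition applies to them in turn. We
claim that
\begin{equation}\label{eq:stepM}
D\Psi^M=\Phi^M-\int(\Phi')^M\,d\mu(\Phi')-e_\Phi,\qquad
e_\Phi\lesssim e^{-ck_1T}\,\Xi_M(\cdot,x).
\end{equation}

There are five contributions to $e_\Phi$, all supported in
$\iota(B(y,2LT))$. The first is the error in (ii). The second is
$[\Delta_X,\zeta]\Psi$, which is controlled by (i). The third comes from
the difference between $\iota^*\Delta_g$ and $\Delta_X$, and is
$\lesssim e^{-\delta r(x)}\Xi(y,\cdot)$. The last two come from
replacing $\zeta$ by $\zeta'$, and $\iota$ by $\iota'$, in each child.
Since $\zeta=\zeta'=1$ on $B(y',LT'/4)$, part (i) and
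Lemma~\ref{lem:chart} bound both changes by a negligible multiple of
$\Xi(y',\cdot)$. Integrating against $|\mu|$ and using \eqref{eq:conv}
gives \eqref{eq:stepM}. From now on $c$ is the constant in this
estimate.

\medskip
{\em The escape function.} For an initial state at $x$ put $p=-4r(x)$.
For a child at $x'$ of a state at $x$ put
\[
p'=\frac{r(x')^2-r(x)^2}{T}.
\]
Since $|r(x')-r(x)|\le1.1\,T$, we have $|p'|\le3\min(r(x),r(x'))$. We
claim that every child satisfies
\begin{equation}\label{eq:escape}
p'\ge p+T.
\end{equation}

This is clear when the parent is initial. Otherwise the parent is itself
the child of a state at some point $x_-$, and $\iota(y_-)$ is within $1$
of $x_-$ by Lemma~\ref{lem:chart}. Let $\xi$ be the geodesic in (iii),
and put $d_t=d(o',\xi(t))$. Then $r(x_-),r(x),r(x')$ differ from
$d_{-T_-},d_0,d_T$ by $O(\tau T)$. Because $X$ has nonpositive
curvature, $d_t^2-t^2$ is convex. Thus
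\[
p'-p\ge\frac{d_T^2-d_0^2}{T}-\frac{d_0^2-d_{-T_-}^2}{T_-}-C\tau r(x)
\ge T+T_--C\tau r(x),
\]
with $C=C(X)$. We choose $\tau\le\epsilon/(2C)$, and \eqref{eq:escape}
follows.

\medskip
{\em The parametrix.} Put $\beta=ck_1\epsilon/24$ and
$\calB=e^{-4\beta r}L^2(M)$. Let $\varrho$ be a small multiple of $k_1$,
such that $C_*\varrho\le\beta/4$ and (iv) applies.

Using a net in $M$, write $v\in\calB$ as a sum of functions $v_i$
supported in disjoint sets of diameter at most $1$, whose
$2$-neighbourhoods have bounded overlap. If the $i$-th set meets
$\{r\le R_0\}$, apply \eqref{eq:h} on $M$. These finitely many pieces
leave a smooth remainder supported in a fixed compact set. For the other
pieces apply \eqref{eq:h} on $X$, in a chart. This gives
\[
D\,\iota_*h_1(\Delta_X)\iota^*v_i
=v_i-\int v_i(\iota y)\,\Phi_y^M\,dy
+O_{L^2}\big(e^{-\delta r/4}\|v_i\|\big),
\]
where $\Phi_y$ is the initial state at $\iota(y)$, with scale equal to
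its step length. The last term accounts for the difference of the
Laplacians and for the change of chart. It is supported near
$\supp v_i$.

We have thus produced a measure $\mu_0$ on initial states. Define
$\mu_{n+1}$ by replacing each active state in $\mu_n$ by the measure
$\mu$ on its children, and discarding the inactive states. Let $Q(z)v$
be the sum of the terms involving $h_1$ and of
$\sum_n\int_{\mathrm{active}}\Psi^M\,d\mu_n$.

To prove convergence, let $u_n$ be the density of the image of
$e^{-\beta p}|\mu_n|$ on $M$. Then $u_0\le Ce^{4\beta r}|v|$. By (ii)
and \eqref{eq:escape}, for large $R_0$,
\[
u_{n+1}\le\calN_{\beta\epsilon/2}\,u_n.
\]
So $\sum_n\|u_n\|_{L^2}\le C\|v\|_\calB$ by Lemma~\ref{lem:schur}. Only
states with bounded $r$ contribute to a given compact set, and for these
$p$ is bounded. Hence $Q(z):\calB\to H^2_{\mathrm{loc}}$ is well defined
and holomorphic in $z$. Summing \eqref{eq:stepM} gives
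\begin{equation}\label{eq:param}
DQ(z)=\Id-E_1(z)-E_2(z),
\end{equation}
where the two holomorphic families $E_1$ and $E_2$ are as follows.

The operator $E_1$ collects the errors $e_\Phi$ and the $O_{L^2}$ terms
above. On the support of $e_\Phi$ we have $r\le2r(x)$. Also
$p\le3r(x)$ and $11\beta r(x)\le ck_1T/2$. Therefore
\[
e^{4\beta r}\int_{\mathrm{active}}|e_\Phi|\,d|\mu_n|
\le\calN_{ck_1\epsilon/4}\,u_n,
\]
and $\|E_1\|_{\calB\to\calB}\le\frac12$ for large $R_0$.

The operator $E_2$ collects the smooth interior remainder and the
functions $\Phi^M$ of the inactive states. It maps $\calB$ boundedly
into $C^1$ functions supported in a fixed compact set. So it is compact
on $\calB$.

\medskip
{\em Identification with the resolvent.} Suppose $\im\sigma>\varrho/2$.
By (iv) the preceding estimates can be repeated with $\beta=0$, now with
$u_{n+1}\le\calN_{\varrho\epsilon/8}u_n$. We take $R_0$ large enough for
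this too. Then $\|E_1\|\le\frac12$ and $E_2$ is compact on $L^2(M)$.

Moreover $Q(z)\calB\subset L^2(M)$ for these $\sigma$. Indeed,
$|\Psi^M|\le C\,\Xi_M(\cdot,x)$ by (iv). The unweighted densities
satisfy $\sum_n\|e^{c'r}u_n\|_{L^2}<\infty$ for some $c'>0$, since $v$
and the kernel of $\calN_{\varrho\epsilon/8}$ both carry exponentially
decaying factors. So Lemma~\ref{lem:schur} applies once more.

Fix such a point $z_0=\sigma_0^2$. There the right side of
\eqref{eq:param} is Fredholm of index zero on $L^2$. Since $M$ is
complete and $\im z_0>0$, the space $D\,C_c^\infty(M)$ is dense in
$L^2$. We can therefore add to $Q(z)$ a fixed finite rank operator
$L^2\to C_c^\infty(M)$ so that the right side of \eqref{eq:param}
becomes invertible on $L^2$ at $z_0$. This changes $E_2$ by a term of
finite rank. The right side is then injective on $\calB$ at $z_0$, and
has index zero, so it is invertible on $\calB$.

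By analytic Fredholm theory, $Q(\Id-E_1-E_2)^{-1}$ is meromorphic in
$|\sigma-k|<\varrho$, with poles of finite rank. Near $\sigma_0$ it
produces $L^2$ solutions of $Du=v$, so there it equals $R(\sigma)$.

The ratio $\varrho/k_1$ depends only on $X$ and $\delta$. The
continuations to different discs agree on overlaps, because they agree
where $\im\sigma>0$. This proves the theorem for $\re\sigma>0$, and
complex conjugation gives the case $\re\sigma<0$.
\end{proof}

\section{Analysis of a single step}
It remains to prove Proposition~\ref{prop:step}. Let
$\calP_\lambda a=\int_Ba(b)e_{\lambda,b}\,db$ be the Poisson transform,
and put
\[
\calW F=[F]_o=\int_\fraka\calP_\lambda F(\lambda,\cdot)\,d\varpi.
\]
We quote two results from harmonic analysis.

The first is Eguchi's Paley--Wiener theorem for $L^p$ Schwartz spaces
\cite[Theorem~4.1.1]{Eg}, of which we need the following part. Let
$t>0$. Suppose $F(\lambda,b)$ is smooth, holomorphic in $\lambda$ on the
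tube $\fraka+it\operatorname{conv}(W\rho)$, and rapidly decreasing there
with all its derivatives. Suppose also that
$\calP_\lambda F(\lambda,\cdot)$ is $W$-invariant in $\lambda$. Then
$F=\tilde u$ for a function $u$ with $|u|\le C\,\Xi^{1+t}$, where $C$ is
bounded by finitely many seminorms of $F$.

The second concerns the normalized intertwining operators
$\calA_w(\lambda)$ on $C^\infty(B)$, which satisfy
$\calP_{w\lambda}\calA_w(\lambda)=\calP_\lambda$; see \cite{KS,Sc}. They
are products, along a reduced word for $w$, of rank one operators
\[
a\longmapsto a(b)+\mathbf c_\alpha(\lambda)^{-1}
\int k_{\alpha,\lambda}(b,b')\,\big(a(b')-a(b)\big)\,db'.
\]
Here $\mathbf c_\alpha$ is the rank one $\mathbf c$-function,
$k_{\alpha,\lambda}$ is the Knapp--Stein kernel, and the integral is
over the fibre of $B\to B_{\{\alpha\}}$ through $b$. For $a\in C^1$ it
converges absolutely in a fixed tube around $\fraka$. These operators
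commute with $K$. Hence, in a fixed tube, $\calA_w(\lambda)$ is
holomorphic and maps $C^{j+N}$ to $C^j$ with norm polynomially bounded
in $\lambda$. If $w$ lies in the subgroup $W_I$ generated by the
reflections in $I$, then $\calA_w(\lambda)$ commutes with multiplication
by functions on $B_I$.

For any amplitude $F$ define
\begin{equation}\label{eq:sharp}
F^\sharp(\lambda)=\sum_{w\in W}\calA_w(w^{-1}\lambda)F(w^{-1}\lambda).
\end{equation}

\begin{lemma}\label{lem:loc}
There are $N,C_0,c_0>0$, depending only on $X$, with the following
property. Let $F=\psi(\lambda)a(b)e^{i\la\lambda,S(b)\ra}$. Assume that
$\psi$ is a Schwartz function whose Euclidean Fourier transform is
supported in $\{|H|\le R\}$, and that $S$ is $\fraka$-valued, with
bounded derivatives of all orders near $\supp a$. Then $\calW F$ has
Fourier transform $F^\sharp$, and for $j\le2$,
\[
|\nabla^j\calW F(x)|\le
C\|\psi\|_N\|a\|_{C^N}\,e^{C_0R-c_0d(o,x)}\,\Xi(x).
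\]
\end{lemma}

\begin{proof}
The function $\calP_\lambda F^\sharp(\lambda)$ equals
$\sum_w\calP_{w\lambda}F(w\lambda)$. So it is $W$-invariant, and its
integral over $\fraka^+$ is $\calW F$. By the Phragm\'en--Lindel\"of
principle, $|\psi(\lambda)|\le C\|\psi\|_N(1+|\lambda|)^{-N}e^R$ for
$|\im\lambda|\le1$ and $N$ even. Now apply Eguchi's theorem to
$F^\sharp$, with one small value of $t$ depending only on $X$. For the
derivatives, apply the same bound to powers of $\Delta_X$ acting on
$\calW F$ and use interior elliptic estimates.
\end{proof}

Our multipliers satisfy the support condition only approximately, and we
use the following {\em truncation}. Suppose $\psi$ is entire, $R=O(T)$,
and for every $N$,
\begin{equation}\label{eq:tube}
\psi(\lambda)\lesssim e^{\eta kR}(1+|\lambda|)^{-N},\qquad
|\im\lambda|\le\eta k.
\end{equation}
A contour shift shows that the Fourier transform of $\psi$, with its
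derivatives, is $\lesssim e^{\eta k(R-|H|)}$. Cut it off smoothly
between $|H|=R+\eta T$ and $|H|=R+\eta T+1$. We obtain a function
$\psi^0$ to which the lemma applies, and each $\|\psi-\psi^0\|_N$ is
negligible. By \eqref{eq:trivial}, replacing $\psi$ by $\psi^0$ in a
packet costs a negligible multiple of $\Xi$.

We also record a bound for $f_T$. Write $\lambda=k\omega+i\lambda'$ with
$|\lambda'|\le\eta k$. Then
\[
\frac{\lambda^2-z}{k^2}=|\omega|^2-1+\frac{2i}{k}\la\omega,\lambda'\ra
+O\Big(\frac\varrho k+\frac{|\lambda'|^2}{k^2}\Big).
\]
Since $|\omega|^2\le2+(|\omega|^2-1)^2$, for small $\eta$ we get, with
an absolute constant $C$,
\begin{equation}\label{eq:fT}
\log|f_T(\lambda)|\le T\la\omega,\lambda'\ra
-\frac{kT}2(|\omega|^2-1)^2
+CT\Big(\varrho+\frac{|\lambda'|^2}k\Big).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
By covariance we may take $y=o$. Write $m=\psi(\lambda)a(b)$. If $\Phi$
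is directed, denote its data by $\nu_-$ and $\gamma_-$, and put
$I_-=I(\nu_-)$. Thus $a=a_{I_-}\circ\gamma_-^{-1}$ and
$d(\gamma_-o,o)\le2C_1\eta T$. An element $\gamma\in G$ acts on each
$B_I$ with $j$-th derivatives $O(e^{Cj\,d(o,\gamma o)})$, where
$C=C(X)$. This is seen from any equivariant projective embedding of
$B_I$. Hence, as a function on $B_{I_-}$,
\begin{equation}\label{eq:rough}
\|a\|_{C^j}\le C_je^{Cj\eta T}.
\end{equation}
For an initial packet $a=1$.

\medskip
{\em Proof of} (i). The quotient $(1-f_T)/(\lambda^2-z)$ is entire and
bounded by $CT(1+|f_T|)$. So the first assertion follows from
\eqref{eq:trivial} and \eqref{eq:fT}. By \eqref{eq:window} and
\eqref{eq:fT}, the multipliers of $\Phi$ and $\Psi$ satisfy
\eqref{eq:tube} with $R$ an absolute multiple of $T$. Truncate them and
apply Lemma~\ref{lem:loc} and \eqref{eq:rough}. The truncated packets
are $\lesssim e^{CT-c_0d(o,\cdot)}\,\Xi$ with $C=C(X)$. This gives the
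second assertion, with $L=L(X)$.

\medskip
{\em Proof of} (ii). We first split in $\lambda$. Let $U$ be the
$2\eta k$-neighbourhood in $\fraka$ of
$\{\lambda\in\fraka^+:|\lambda|=k\}$. Partition $U$ into finitely many
sets $U_\nu\subset B(k\nu,3\eta k)$, where the $\nu$ are unit vectors in
$\fraka^+$.

For real $\lambda$, the factor $\psi$ is negligible at distance
$\ge\eta k/3$ from $\fraka^+$, and $f_T$ is negligible at distance
$\ge\eta k/3$ from the sphere $|\lambda|=k$. At all other points
$1-\chi_U^T$ is negligible. So we may replace $\psi f_T$ by
$\sum_\nu\psi f_T\chi^T_{U_\nu}$. If $\Phi$ is directed, then by
\eqref{eq:window} we may also drop all terms except those with
\begin{equation}\label{eq:near}
|\nu-\nu_-|\le10\eta.
\end{equation}

Fix a remaining $\nu$, and put $H=T\nu$ and
$\psi_\nu=\psi f_T\chi^T_{U_\nu}e^{i\la\lambda,H\ra}$. The last factor
turns the first term of \eqref{eq:fT} into
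$T\la\omega-\nu,\lambda'\ra$. This is at most
$T\eta\,(3\eta k+\dist(k\omega,U_\nu))$, and the distance term is
absorbed by \eqref{eq:window}. So $\psi_\nu$ satisfies \eqref{eq:tube}
with $R$ an absolute multiple of $\eta T$. We replace it by its
truncation $\psi_\nu^0$. Note that $\|\psi^0_\nu\|_N\lesssim1$, and that
$(1+|\lambda|)^N\psi^0_\nu$ is negligible outside $B(k\nu,4\eta k)$.

Next we split in $b$. For $\kappa\in K$ put $\gamma=\kappa e^H$. The
integral $\int_Ka_0(\gamma^{-1}b)\,d\kappa$ does not depend on $b$. Its
value $v_H$ is comparable to $e^{-2\rho(H)}$. We have
$A(\gamma o,\gamma b)=H+S(b)$, where, in terms of the Iwasawa projection
$\mathbf H$,
\[
S(\bar nb_0)=\mathbf H(e^H\bar ne^{-H})-\mathbf H(\bar n).
\]
Conjugation by $e^H$ does not expand $\bar N$, so $S$ and its
derivatives are bounded near $\supp a_0$, uniformly in $H\in\fraka^+$.
By \eqref{eq:cocycle}, the contribution of $\nu$ to $[f_Tm]_o(x)$ is
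\begin{equation}\label{eq:split}
\frac{e^{-\rho(H)}}{v_H}\int_K\phi_\kappa(\gamma^{-1}x)\,d\kappa,\qquad
\phi_\kappa=\calW F_\kappa,
\end{equation}
where
\[
F_\kappa(\lambda,b)=\psi_\nu^0(\lambda)\,a(\gamma b)\,a_0(b)\,
e^{\la i\lambda-\rho,S(b)\ra}.
\]
By \eqref{eq:Xi},
\begin{equation}\label{eq:average}
\frac{e^{-\rho(H)}}{v_H}\int_K\Xi(\gamma^{-1}x)\,d\kappa
\le CT^N\,\Xi(x).
\end{equation}
So bounds by multiples of $\Xi$ pass from $\phi_\kappa$ to
\eqref{eq:split} with only polynomial loss.

The main point is that the roughness \eqref{eq:rough} has now
disappeared. By \eqref{eq:near}, $\alpha(\nu)\ge\tau/2$ for every simple
root $\alpha\notin I_-$. Hence $e^H$ contracts the open cell of
$B_{I_-}$, in exponential coordinates, by a factor $e^{-\tau T/2}$. As
$\eta\ll\tau$, all derivatives of $b\mapsto a(\gamma b)$ are bounded on
$\supp a_0$. Lemma~\ref{lem:loc} and \eqref{eq:trivial} give
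\begin{equation}\label{eq:phi}
\phi_\kappa(x)\lesssim
\min\big(1,e^{C_2\eta T-c_0d(o,x)}\big)\,\Xi(x).
\end{equation}
Here $C_2$ is an absolute multiple of $C_0$; in particular it does not
depend on $C_1$. We now fix $C_1=(C_2+1)/c_0$.

It remains to write $\phi=\phi_\kappa$ as a superposition of directed
packets. Put $F=F_\kappa$, $I=I(\nu)$, $V=V(\nu)$ and
$m'=\chi_V^Ta_I$. Since $\calP_\lambda F^\sharp(\lambda)$ is
$W$-invariant, $\phi=\calW(\chi^T_{\fraka^+}F^\sharp)$. Since
$\tilde\phi=F^\sharp$, Fubini's theorem gives
$\int_X\phi(x')[m']_{x'}\,dx'=\calW(m'F^\sharp)$. Therefore
\begin{equation}\label{eq:reproduce}
\phi-\int_X\phi(x')\,[m']_{x'}\,dx'
=\calW\big(\chi^T_{\fraka^+\setminus V}F^\sharp\big)
+\calW\big(\chi^T_V(1-a_I)F^\sharp\big).
\end{equation}

We claim that both amplitudes on the right are negligible in each norm
$\|\cdot\|_N$. The term of \eqref{eq:sharp} indexed by $w$ is
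$\lesssim1$, and is negligible outside $B(kw\nu,4\eta k)$. For
$\lambda\in\fraka^+$ we have $|\lambda-kw\nu|\ge|\lambda-k\nu|$. So all
these balls are at distance at least $\eta k$ from
$\fraka^+\setminus V$, and \eqref{eq:window} handles the first
amplitude.

In the second amplitude the terms with $w\in W_I$ vanish, because
$1-a_I$ commutes with $\calA_w$ and annihilates $F$. If $w\notin W_I$,
there is a positive root $\alpha$ outside the span of $I$ with
$w^{-1}\alpha<0$. Then $\alpha(\nu)>\tau$ and $\alpha(w\nu)\le0$, so
$|w\nu-\nu|\ge10\eta$. The corresponding ball is at distance at least
$\eta k$ from $V$. This proves the claim, and by \eqref{eq:trivial} the
right side of \eqref{eq:reproduce} is bounded by a negligible multiple
of $\Xi$.

By \eqref{eq:phi} and \eqref{eq:conv}, the part of the integral in
\eqref{eq:reproduce} over $d(o,x')>C_1\eta T$ is
$\lesssim e^{-\eta T}\Xi$. For the other $x'$, the function
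$[m']_{x'}(\gamma^{-1}\,\cdot)$ is a directed packet with data
$\nu,\gamma$, scale $T$, base point $y'=\gamma x'$ and predecessor
$\gamma e^{-H}o=o$. Substituting in \eqref{eq:split} proves (ii), with
\[
d\mu=\sum_\nu\frac{e^{-\rho(H)}}{v_H}\,\phi_\kappa(x')\,
1_{d(o,x')\le C_1\eta T}\,dx'\,d\kappa.
\]
The bounds on the error and on the density follow from
\eqref{eq:average} and \eqref{eq:phi}.

\medskip
{\em Proof of} (iii). If $\phi_\kappa\ne0$, then $a(b')\ne0$ for some
$b'=\gamma\bar nb_0$ with $\bar nb_0\in\supp a_0$. The flat sector
\[
\fraka^+\ni Z\longmapsto\kappa\,(e^H\bar ne^{-H})\,e^Zo
\]
is asymptotic to the chamber $b'$. Its vertex is within $O(1)$ of $o$,
and its point $Z=H$ is within $O(1)$ of $\gamma o$.

Choose a unit vector $\nu_0\in\fraka^+$, annihilated by the roots in
$I_-$, with $|\nu_0-\nu_-|\le C\tau$. By \eqref{eq:near}, $y'$ is within
$C\tau T$ of the point $Z=T\nu_0$ of the sector. The endpoint at
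infinity of the ray $Z=t\nu_0$ depends only on the image of $b'$ in
$B_{I_-}$. Since $a(b')\ne0$, this is also the image of
$\gamma_-\bar n'b_0$ for some $\bar n'$ in a fixed compact subset of
$\bar N$.

Put $\xi(t)=\gamma_-\bar n'e^{t\nu_0}o$. Then $\xi(0)$ is within
$C\eta T$ of $o=y$, and $\xi$ is asymptotic to the ray $Z=t\nu_0$ as
$t\to+\infty$. The distance between asymptotic rays does not increase,
so $d(\xi(T),y')\le C\tau T$. For $t\le0$ the point $\xi(t)$ is within
$O(1)$ of $\gamma_-e^{t\nu_0}o$, so $d(\xi(-T_-),y_-)\le C\tau T$.

\medskip
{\em Proof of} (iv). For real $\lambda$ and $\im\sigma>\varrho/2$,
\[
|f_T(\lambda)|\le
\exp\Big(-\frac{T\im z}{2k}+\frac{T(\im z)^2}{k^3}\Big)
\le e^{-\varrho T/4}.
\]
So $|(1-f_T)/(\lambda^2-z)|\le2/\im z$, which gives the bound on $\Psi$.
If $\varrho/k_1$ is small, negligible quantities are
$O(e^{-\varrho T/4})$. Hence $\|\psi_\nu^0\|_N\le Ce^{-\varrho T/4}$ and
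$|\phi_\kappa|\le Ce^{-\varrho T/4}\,\Xi$. The bound on the density
follows from \eqref{eq:average}.
\end{proof}

With this, Theorem~\ref{thm:main} is proved.

\section{Future directions}
Theorem~\ref{thm:main} falls short of the rank one theory in two ways.
First, it reaches only a neighbourhood of the spectrum, and says nothing
at the threshold $\lambda_0$. For metrics as in
Theorem~\ref{thm:planes} which have a full expansion in $e^{-s_1}$ and
$e^{-s_2}$, one may hope for a continuation to the whole Riemann surface
of \cite{MV2}. This would require solving away the errors in
\eqref{eq:stepM} to all orders, instead of treating them as new sources.

Second, Definition~\ref{def:as} requires the geometry to become
symmetric along the walls as well as inside the chamber. In the setting
of \cite{BM2} the limits along the walls are not symmetric, and vary
from point to point. To treat these by our method one would need a
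version of Proposition~\ref{prop:step} for the limiting models.

We have also not shown that $(\lambda_0,+\infty)$ is free of
eigenvalues, which would call for a unique continuation theorem at
infinity. Finally, the asymptotic distribution of the poles in the strip
is open. It would be interesting to know how much of the projective
plane at infinity they determine.

\end{document}
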